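\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\per}{\operatorname{Per}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title[Embedded minimal hypersurfaces]{The existence of embedded minimal
hypersurfaces: a proof without replacements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Pitts and Schoen--Simon that every
closed Riemannian manifold of dimension $n+1\geq 3$ contains a closed minimal
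hypersurface, smooth and embedded outside a set of dimension at most $n-7$.
An elementary alternative shows that the width is attained either by a boundary
which minimizes area in all small balls, or by a limit of boundaries which are
stable outside three shrinking balls.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the following theorem.

\begin{theorem}\label{t:existence}
Every smooth closed Riemannian manifold $M$ of dimension $n+1\geq 3$ contains a
nonempty closed embedded minimal hypersurface $\Sigma$ whose singular set has
Hausdorff dimension at most $n-7$.
\end{theorem}

Here $\Sigma$ is the support of a stationary integer rectifiable varifold.
Outside a closed set $\Sing\Sigma$, which is empty if $n\leq 6$, it is a smooth
embedded hypersurface of finite area without boundary. The case $n=1$ is the
classical existence of a simple closed geodesic and, as in \cite{DT}, we do not
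discuss it. We may and do assume that $M$ is connected.

Pitts \cite{P}, building on Almgren \cite{Alm}, proved the theorem for
$n\leq 5$, and Schoen and Simon \cite{SS} proved it for all $n$. De Lellis and
Tasnady \cite{DT} found a much shorter proof with the same architecture. A
minimizing sequence of sweepouts is pulled tight, a combinatorial argument
yields a varifold which is almost minimizing in annuli, replacements are
constructed, and successive replacements are glued by a tangent cone analysis and
unique continuation. Guaraco \cite{Gua} gave another proof through the
Allen--Cahn equation. Its existence part is short, but its regularity part
rests on \cite{HT,TW} and on Wickramasekera's deep extension \cite{Wic} of
\cite{SS}.

Our proof has none of these steps. It takes from the literature the same two
regularity theorems as \cite{DT}: the one for perimeter minimizers and the one
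of Schoen and Simon. The idea is as follows. Let $W$ be the min--max value. Cut
an almost optimal sweepout into steps supported in small balls, and try to bring
each slice below $W$ by changing it in one ball of radius $r$. If some slices
resist, their limit minimizes area in small balls and we are done. If none
resists, we find two sets of perimeter less than $W$, on opposite sides of the
mountain pass, which differ only in three balls. Minimizing outside the balls
makes them stable there. This cannot lower both perimeters by much, or we could
cross the pass below $W$. Letting $r\to0$ gives a stable minimal hypersurface.

Several ingredients are old. Discrete families and local shortening go back to
Birkhoff \cite{B}. Interpolation by cutting and pasting is due to Almgren and
Pitts (see \cite{CL,CLS} for versions for sets), as is the idea of paying for a
loss in one region with a gain in another. Lemma \ref{l:pair} is a variant, for
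pairs of sets, of the constrained minimization in \cite{P,DT}. The closest
relative of our alternative is the theorem of Chodosh, Liokumovich and Spolaor
\cite{CLS} that instability of an optimal min--max hypersurface forces it to be
locally minimizing on one side. That theorem uses the Almgren--Pitts regularity
theory as an input. What appears to be new here is Proposition
\ref{p:alternative} and its use in place of that theory.

\subsection{Min--max surfaces}
We also prove the min--max form of the theorem, which is Theorem 0.7 of
\cite{DT}. The following notions are taken from that paper.

\begin{definition}\label{d:sweep}
A {\em generalized smooth family} consists of closed sets $\Gamma_t\subset M$
and finite sets $P_t$, $t\in[0,1]^k$, such that:
\begin{itemize}
\item $\Gamma_t\setminus P_t$ is a smooth hypersurface, and
$\Gamma_\tau\to\Gamma_t$ smoothly on compact subsets of $M\setminus P_t$ as
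$\tau\to t$;
\item $\Gamma_t$ is Hausdorff continuous in $t$, and $\cH^n(\Gamma_t)$ is finite
and smooth in $t$.
\end{itemize}
It is a {\em sweepout} if $k=1$ and
$\partial\Omega_t\subset\Gamma_t\subset\partial\Omega_t\cup P_t$ for open sets
$\Omega_t$ which move from $\Omega_0=\emptyset$ to $\Omega_1=M$ continuously in
$L^1$. Two sweepouts are {\em homotopic} if they are the restrictions to
$\{0\}\times[0,1]$ and $\{1\}\times[0,1]$ of a generalized smooth family on
$[0,1]^2$.
\end{definition}

For a collection $\Lambda$ of sweepouts put
$m_0(\Lambda)=\inf_\Lambda\max_t\cH^n(\Gamma_t)$. Slices $\Gamma^k_{t_k}$ of
sweepouts $\{\Gamma^k_t\}\in\Lambda$ form a {\em min--max sequence} if both
$\max_t\cH^n(\Gamma^k_t)$ and $\cH^n(\Gamma^k_{t_k})$ tend to $m_0(\Lambda)$.

\begin{theorem}\label{t:main}
Let $n\geq2$ and let $\Lambda$ be a nonempty collection of sweepouts, closed
under homotopy. Then some min--max sequence converges as varifolds to a
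hypersurface as in Theorem \ref{t:existence}, with integer multiplicities. The
limit can be taken to be either stable, or a multiplicity one boundary which
minimizes perimeter in all small balls.
\end{theorem}

Section \ref{s:prel} lists the results we quote, and Section \ref{s:overview}
reduces both theorems to four propositions. Sections \ref{s:alt} and
\ref{s:reg} complete the proof of Theorem \ref{t:existence}. Section
\ref{s:smooth} is needed only for Theorem \ref{t:main}. The appendix, which is
not used elsewhere, treats homotopies with fixed ends.

\section{Preliminaries}\label{s:prel}

\subsection{Notation}
$B_r(x)$ is the open geodesic ball. We fix $r_0>0$ below the injectivity radius
and $\kappa$ such that $\cH^n(\partial B_r(x))\leq\kappa r^n$ for all $x$ and
all $r\leq r_0$. Two sets {\em agree} in $A$ if their symmetric difference meets
$A$ in a null set.

\subsection{Caccioppoli sets and Plateau's problem}
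We refer to \cite{Giu,AFP}. Let $\cC$ be the space of sets of finite perimeter
in $M$, modulo null sets, with the distance $\Vol(E\triangle F)$. Write
$\per(E,A)=|D\ind_E|(A)$ and $\per(E)=\per(E,M)$. For $U$ open,
$\per(E,U)$ depends only on $E\cap U$ and is lower semicontinuous in $E$. The
sets $\{\per\leq a\}$ are compact, and $\per(E\setminus F)\leq\per(E)+\per(F)$.
We use the usual cut and paste argument in the following form.

\begin{lemma}\label{l:paste}
Let $E_k\to E$ in $\cC$, $x\in M$ and $r\leq r_0$. There are a subsequence and a
ball $B=B_s(x)$, $r/2<s<r$, with the following property. If $F\in\cC$ agrees
with $E$ outside $B_{r/2}(x)$, then $F_k=(F\cap B)\cup(E_k\setminus B)$
satisfies
\[
\per(F_k)\leq\per(E_k)-\per(E_k,B)+\per(F,B)+o(1).
\]
\end{lemma}

\begin{proof}
For a.e.\ $s$ the traces of $E$ and of all the $E_k$ on both sides of
$\partial B$ are their restrictions to $\partial B$. Then
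\[
\per(F_k)=\per(F,B)+\per(E_k,M\setminus\overline B)
+\cH^n\big((E_k\triangle E)\cap\partial B\big).
\]
The integral in $s$ of the last term is at most $\Vol(E_k\triangle E)$. Along a
subsequence this term therefore tends to $0$ for a.e.\ $s$.
\end{proof}

We say that $E$ {\em minimizes perimeter} in an open set $U$ if
$\per(E)\leq\per(F)$ whenever $F$ agrees with $E$ outside a compact subset of
$U$. The next theorem is due to De Giorgi, Almgren, Simons and Federer; see
\cite{Giu} and Section 37 of \cite{Si}.

\begin{theorem}\label{t:DG}
If $E$ minimizes perimeter in $U$, then the support of $D\ind_E$ in $U$ is a
smooth embedded hypersurface outside a relatively closed set of dimension at
most $n-7$, which is empty if $n\leq6$.
\end{theorem}

\subsection{Theory of varifolds}
We follow \cite{Si}. The weight of an $n$--varifold $V$ is $\|V\|$, and its
first variation is $\delta V(X)=\int\operatorname{div}_\pi X\,dV(x,\pi)$. The
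multiplicity one varifold of the reduced boundary of $E\in\cC$ is
$|\partial E|$. Its weight is $\per(E,\cdot)$.

A {\em minimal hypersurface} in $U$ is a stationary integer rectifiable varifold
in $U$ whose support has the regularity stated in Theorem \ref{t:DG}. It is
{\em stable} if its second variation is nonnegative for all vector fields with
compact support in $U$ away from the singular set.

We use the monotonicity formula and, for $n=2$ only, the existence of tangent
cones and Allard's theorem \cite{All} that a stationary integer rectifiable
varifold is smooth near a point of density one. For Theorem \ref{t:main} we also
need Reshetnyak's continuity theorem (Theorem 2.39 of \cite{AFP}), which gives
\begin{equation}\label{e:resh}
E_k\to E\ \text{ and }\ \per(E_k)\to\per(E)
\quad\Longrightarrow\quad|\partial E_k|\to|\partial E|.
\end{equation}

\subsection{The Schoen--Simon theorem}
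The following statements are Theorems 2 and 3 of \cite{SS}; see also \cite{Bel}.

\begin{theorem}\label{t:SS}
(i) Let $V$ be a stationary integer rectifiable varifold in $U$, and let $S$ be
closed with $\cH^{n-2}(S)=0$. If $V$ is smooth, embedded and stable in
$U\setminus S$, then $V$ is a minimal hypersurface in $U$.

(ii) Let $V_k$ be stable minimal hypersurfaces in $U$, with bounded masses, for
metrics $g_k$ converging smoothly to $g$. Then a subsequence converges as
varifolds to a (possibly zero) stable minimal hypersurface $V$ for $g$. Away
from $\Sing V$ the convergence is locally smooth and graphical, possibly with
several sheets.
\end{theorem}

Both statements are local, and in a ball the regular part is two--sided.
Multiplicities cause no difficulty. They are locally constant on the regular
part, and a cutoff around the singular set shows that the support, taken with
multiplicity one, is again stationary.

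\section{Proof of Theorems \ref{t:existence} and \ref{t:main}}\label{s:overview}

\subsection{Paths and chains}

\begin{definition}
A {\em path} is a continuous map $[0,1]\to\cC$. An {\em $r$--chain} is a finite
sequence in $\cC$ in which any two consecutive terms agree outside some ball of
radius $r$. The {\em height} of a path or chain is the supremum of the
perimeters of its members.
\end{definition}

The perimeter need not be continuous along a path. This makes it easy to pass
between paths and chains.

\begin{propos}\label{p:chains}
Let $0<r\leq r_0$.
\begin{itemize}
\item[(a)] If $E,F\in\cC$ agree outside $m$ balls of radius $r$, they are joined
by a path of height at most $\max\{\per(E),\per(F)\}+m\kappa r^n$.
\item[(b)] If $E_k\to E$ and $\limsup\per(E_k)<a$, then for large $k$ the sets
$E_k$ and $E$ are joined by an $r$--chain and by a path, both of height less
than $a$.
\item[(c)] The ends of a path of height less than $a$ are joined by an
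$r$--chain of height less than $a$.
\end{itemize}
\end{propos}

The {\em width} $W$ is the infimum of the heights of paths from $\emptyset$ to
$M$. It is finite by (a), since finitely many balls cover $M$. It is positive by
the isoperimetric inequality, since each such path contains a set of volume
$\Vol(M)/2$. We split $\{\per<W\}$ into
\begin{align*}
\cA&=\{E: \text{a path of height less than $W$ joins $\emptyset$ to $E$}\},\\
\cB&=\{E:\per(E)<W\}\setminus\cA .
\end{align*}
Then $\emptyset\in\cA$ and $M\in\cB$, and no path of height less than $W$ joins
$\cA$ to $\cB$. Hence (b) gives:
\begin{equation}\label{e:sides}
\begin{gathered}
\text{if $E_k\to E$ and $\limsup\per(E_k)<W$, then for large $k$}\\
\text{the sets $E_k$ and $E$ lie both in $\cA$ or both in $\cB$.}
\end{gathered}
\end{equation}

For Theorem \ref{t:main} we must record where our sets come from. Call a
sequence $\{E_k\}$ {\em admissible} if each $E_k$ is a term of an $r_k$--chain
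from $\emptyset$ to $M$ of height at most $W+o(1)$, with $r_k\to0$. By (c), every
sequence in $\cA$ is admissible: go from $\emptyset$ to $E_k$, return, and then
go to $M$.

\subsection{The alternative}

\begin{propos}\label{p:alternative}
At least one of the following holds.
\begin{itemize}
\item[(I)] Some $E\in\cC$ with $\per(E)=W$ minimizes perimeter in every ball of
some fixed radius. It is the limit of an admissible sequence $\{E_k\}$ with
$\per(E_k)\to W$.
\item[(II)] For every $r\leq r_0$ there are $F\in\cA$ and $F'\in\cB$ which agree
outside three balls of radius $r$.
\end{itemize}
\end{propos}

\begin{propos}\label{p:stable}
If (II) holds, there are $G_k\in\cA$ such that $|\partial G_k|$ converges to a
stable minimal hypersurface in $M$ of mass $W$.
\end{propos}

\begin{proof}[Proof of Theorem \ref{t:existence}]
In case (I), $|\partial E|$ is stationary in small balls, hence in $M$ by a
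partition of unity. By Theorem \ref{t:DG} it is a minimal hypersurface. In case
(II) we apply Proposition \ref{p:stable}. In both cases the mass is $W>0$.
\end{proof}

\subsection{Smooth sweepouts}

\begin{propos}\label{p:smooth}
Let $\Lambda$ be as in Theorem \ref{t:main}. If $\{E_k\}$ is admissible and
$|\partial E_k|$ converges to a varifold $V$ of mass $W$, then $m_0(\Lambda)=W$
and $V$ is the limit of a min--max sequence.
\end{propos}

Theorem \ref{t:main} follows by applying this to $\{E_k\}$ in case (I), using
\eqref{e:resh}, and to $\{G_k\}$ in case (II).

\section{The existence of chains and the alternative}\label{s:alt}

\subsection{Proof of Proposition \ref{p:chains}}
(a) Let $x_1,\dots,x_m$ be the centers of the balls. The sets
$E\setminus\bigcup_jB_{tr}(x_j)$, $t\in[0,1]$, form a path of height at most
$\per(E)+m\kappa r^n$. The corresponding path for $F$ ends at the same set.

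(b) For chains it suffices to prove the claim along a subsequence, since the
argument then applies to any subsequence of $\{E_k\}$. Cover $M$ by balls
$B_{r/2}(x_j)$, $j=1,\dots,m$. Apply Lemma \ref{l:paste} at $x_1$ with $F=E$. We
get sets $E^1_k\to E$, equal to $E$ in a ball $B\supset B_{r/2}(x_1)$ and to
$E_k$ outside $B$. Since $\per(E,B)\leq\liminf\per(E_k,B)$, we have
\[
\per(E^1_k)\leq\per(E_k)+o(1).
\]
Repeat with $\{E^1_k\}$ at $x_2$, and so on. After $m$ steps $E^m_k=E$, and
$E_k,E^1_k,\dots,E^m_k$ is an $r$--chain of height at most $\per(E_k)+o(1)$.

To get a path, choose $a'$ and $\rho\leq r_0$ with $\limsup\per(E_k)<a'$ and
$a'+\kappa\rho^n<a$. Take a $\rho$--chain of height less than $a'$ and fill in
each of its steps by (a).

(c) Call two parameters equivalent if the corresponding sets are joined by an
$r$--chain of height less than $a$. By (b) the equivalence classes are open in
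$[0,1]$, so there is only one. \qed

\subsection{Proof of Proposition \ref{p:alternative}}
Suppose that (II) fails for some $r$. Call a set {\em reducible} if it agrees,
outside one ball of radius $r$, with a set of perimeter less than $W$.

\medskip

{\bf Step 1: Every $r$--chain from $\emptyset$ to $M$ has an irreducible term.}
Suppose that all terms of such a chain $D_0,\dots,D_N$ are reducible. Choose
$F_i\in\cA\cup\cB$ agreeing with $D_i$ outside a ball of radius $r$, with
$F_0=\emptyset$ and $F_N=M$. For some $i$ we have $F_i\in\cA$ and
$F_{i+1}\in\cB$. Since $F_i,D_i,D_{i+1},F_{i+1}$ is an $r$--chain, $F_i$ and
$F_{i+1}$ agree outside three balls of radius $r$. This contradicts the choice
of $r$.

\medskip

{\bf Step 2: The limit.}
For $k>1/r$, Proposition \ref{p:chains}(c) gives a $(1/k)$--chain from
$\emptyset$ to $M$ of height less than $W+1/k$. It is also an $r$--chain, so it
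has an irreducible term $E_k$. The sequence $\{E_k\}$ is admissible and
$W\leq\per(E_k)<W+1/k$. Along a subsequence $E_k\to E$, and the measures
$\per(E_k,\cdot)$ converge weakly to a measure $\mu\geq\per(E,\cdot)$ of total
mass $W$.

Fix $x\in M$, and let $B$, $F$ and $F_k$ be as in Lemma \ref{l:paste}. Since
$E_k$ is irreducible, $\per(F_k)\geq W=\per(E_k)+o(1)$. The lemma then gives
$\per(E_k,B)\leq\per(F,B)+o(1)$, and so
\[
\per(E,B)\leq\mu(B)\leq\liminf_k\per(E_k,B)\leq\per(F,B).
\]
Thus $E$ minimizes perimeter in $B_{r/2}(x)$. The choice $F=E$ shows that
$\mu=\per(E,\cdot)$ in $B$. As $x$ is arbitrary, $\per(E)=\mu(M)=W$, and (I)
holds. \qed

\section{The existence and regularity of the stable limit}\label{s:reg}

\subsection{Minimizing pairs}

\begin{lemma}\label{l:pair}
Let $Z\subset M$ be closed, and suppose that some pair in $\cA\times\cB$ agrees
outside $Z$. Then there is such a pair $(G,G')$ for which $|\partial G|$ is a
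stable minimal hypersurface in $M\setminus Z$.
\end{lemma}

\begin{proof}
Minimize $\max\{\per(G),\per(G')\}$ over all such pairs. The infimum is less than
$W$. By compactness and \eqref{e:sides}, a minimizing sequence subconverges to a
pair $(G,G')\in\cA\times\cB$ which agrees outside $Z$. By lower semicontinuity
this pair is a minimizer.

We claim that $\per(H)\geq\per(G)$ for every $H$ which is sufficiently close to
$G$ in $\cC$ and agrees with $G$ in some neighborhood of $Z$. Otherwise there are
such sets $H_j\to G$ with $\per(H_j)<\per(G)$. Make the same change in $G'$, that
is, put $H'_j=(H_j\setminus Z)\cup(G'\cap Z)$. Then $H_j'\to G'$ and, by the
locality of the perimeter,
\[
\per(H'_j)-\per(G')=\per(H_j)-\per(G)<0 .
\]
By \eqref{e:sides}, $(H_j,H'_j)\in\cA\times\cB$ for large $j$. This contradicts
minimality.

The claim shows that $G$ minimizes perimeter in all sufficiently small balls of
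$M\setminus Z$, so Theorem \ref{t:DG} applies. The claim also applies, for short
times, to the images of $G$ under the flow of any vector field compactly
supported in $M\setminus Z$. This gives stationarity and stability.
\end{proof}

\subsection{Removing a point}
The next lemma is standard, and it is where we need $n\geq2$. The argument for
$n=2$ follows the last step of \cite{DT}.

\begin{lemma}\label{l:point}
Let $V$ be a varifold of finite mass in a ball $B$ centered at $p$, with
$\|V\|(\{p\})=0$. If $V$ is a stable minimal hypersurface in $B\setminus\{p\}$,
then it is one in $B$.
\end{lemma}

\begin{proof}
Let $\eta_\rho$ be a cutoff function supported in $B_\rho(p)$, equal to $1$ near
$p$, with $|\nabla\eta_\rho|\leq2/\rho$. For $X$ compactly supported in $B$,
\begin{equation}\label{e:cutoff}
|\delta V(X)|=|\delta V(\eta_\rho X)|
\leq C\big(\|X\|_{C^1}+\rho^{-1}|X(p)|\big)\,\|V\|(B_\rho(p)).
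\end{equation}
Letting $\rho\to0$ gives $\delta V(X)=0$ whenever $X(p)=0$. The proof of the
monotonicity formula at $p$ uses only radial fields, which vanish at $p$. Hence
$\|V\|(B_\rho(p))\leq C\rho^n$. Since $n\geq2$, \eqref{e:cutoff} now shows that
$V$ is stationary in $B$.

If $p$ turns out to be a regular point, stability extends across it, because a
point has zero capacity. So only regularity remains. For $n\geq3$ it follows from
Theorem \ref{t:SS}(i), since $\cH^{n-2}(\{p\})=0$.

Let $n=2$ and let $p$ lie in the support $\Sigma$ of $V$. By Theorem
\ref{t:SS}(ii), every sequence of blowups of $V$ at $p$ subconverges, smoothly
away from the origin, to a minimal cone with smooth embedded link. The link
consists of disjoint great circles, so it is a single one. In particular
$\Sigma$ is transversal to all small spheres around $p$. Near $p$ the surface
$\Sigma\setminus\{p\}$ is therefore a finite disjoint union of annuli
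$\Sigma_i$, each meeting every small sphere in one embedded closed curve. After
rescaling, this curve is close to a great circle and covers it. Being embedded,
it covers it once.

Each $\Sigma_i$, taken with multiplicity one, is stationary across $p$ by the
first paragraph, and we have just seen that its density at $p$ is one. By
Allard's theorem $\Sigma_i\cup\{p\}$ is a smooth minimal disk. Two such disks
meeting only at $p$ would be tangent there, with one on one side of the other.
The strong maximum principle excludes this. So there is only one disk, and $p$
is regular.
\end{proof}

\subsection{Proof of Proposition \ref{p:stable}}

{\bf Step 1: Set up.}
Let $r_k\to0$. By (II) and Lemma \ref{l:pair} there are $G_k\in\cA$ and
$G'_k\in\cB$ which agree outside a union $Z_k$ of three closed balls of radius
$r_k$, and such that $|\partial G_k|$ is a stable minimal hypersurface in
$M\setminus Z_k$. Along a subsequence $Z_k$ converges to a set $S$ of at most
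three points, $|\partial G_k|\to V$ and $|\partial G'_k|\to V'$. The varifolds
$V$ and $V'$ have mass at most $W$ and coincide in $M\setminus S$. By Theorem
\ref{t:SS}(ii), $V$ is a stable minimal hypersurface in $M\setminus S$. We will
show that
\begin{equation}\label{e:mass}
\|V\|(M\setminus S)=W .
\end{equation}
Then $\|V\|(S)=0$, and Lemma \ref{l:point} completes the proof.

\medskip

{\bf Step 2: No mass is lost.}
Suppose that \eqref{e:mass} fails. Then each of $V$ and $V'$ either has mass less
than $W$ or gives positive mass to $S$. Let $d=\dist(\cdot,S)$, and fix
$\chi\in C^\infty_c([0,1))$ equal to $1$ near $0$. For small $\rho$ consider the
smooth vector field
\[
X=-\chi(d/\rho)\,d\,\nabla d .
\]
At the points of $S$ we have $\nabla X=-\mathrm{Id}$, and $|\nabla X|\leq C$
everywhere, with $C$ independent of $\rho$. Hence
\[
\delta V(X)\leq-n\|V\|(S)+C\|V\|(\{0<d<\rho\}),
\]
and likewise for $V'$. The last term tends to $0$ with $\rho$. We can therefore
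fix $\rho$ so that each of $V$ and $V'$ either has mass less than $W$ or has
negative first variation along $X$.

Let $\varphi_t$ be the flow of $X$. The function
$f_k(t)=\per(\varphi_t(G_k))$ is the integral of the tangential Jacobian of
$\varphi_t$ against $|\partial G_k|$. So $f_k$ converges in $C^1([0,1])$ to
$f(t)=\|(\varphi_t)_\sharp V\|(M)$. For every sufficiently small $\tau>0$ we have
\begin{equation}\label{e:down}
f(\tau)<W\qquad\text{and}\qquad\max_{[0,\tau]}f_k<W\quad\text{for large }k.
\end{equation}
This is clear if $f(0)<W$. Otherwise $f(0)=W$ and $\dot f(0)<0$. Then $f$ and,
for large $k$, $f_k$ decrease on $[0,\tau]$, and \eqref{e:down} follows from
$f_k(0)<W$. The same holds for $G'_k$, and we fix one $\tau$ for both.

By \eqref{e:down}, for large $k$ we have $\varphi_\tau(G_k)\in\cA$ and
$\varphi_\tau(G'_k)\in\cB$, and both perimeters are at most $W-\eps$ for a fixed
$\eps>0$. These two sets agree outside three balls of radius $Lr_k$, where $L$
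is a Lipschitz constant for $\varphi_\tau$. Proposition \ref{p:chains}(a) joins
them by a path of height at most $W-\eps+3\kappa(Lr_k)^n$. For large $k$ this is
less than $W$, a contradiction. \qed

\medskip

The proof of Theorem \ref{t:existence} is now complete.

\section{The existence of smooth sweepouts}\label{s:smooth}

To prove Proposition \ref{p:smooth} we smooth the terms of a chain and then fill
in its steps.

\subsection{Smoothing a chain}

\begin{lemma}\label{l:mollify}
Let $D_0,\dots,D_N$ be an $r$--chain from $\emptyset$ to $M$. There are
$2r$--chains $D^j_0,\dots,D^j_N$ from $\emptyset$ to $M$, made of open sets with
smooth boundary, such that $D^j_i\to D_i$ and $\per(D^j_i)\to\per(D_i)$ as
$j\to\infty$.
\end{lemma}

\begin{proof}
Mollify all the $\ind_{D_i}$ at scale $1/j$, using the same charts, partition of
unity and kernel. The resulting smooth functions satisfy $u^j_i\to\ind_{D_i}$ in
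$L^1$ and $\int|\nabla u^j_i|\to\per(D_i)$; see \cite{Giu,MPPP}. Moreover
$u^j_0=0$, $u^j_N\to1$ uniformly, and for large $j$ we have $u^j_i=u^j_{i+1}$
outside a ball of radius $2r$.

For $t\in(0,1)$ the sets $\{u^j_i>t\}$ converge to $D_i$, so
$\liminf_j\per(\{u^j_i>t\})\geq\per(D_i)$. On the other hand, the coarea formula
and Fatou's lemma give
\[
\int_0^1\liminf_j\sum_i\per(\{u^j_i>t\})\,dt\leq\sum_i\per(D_i).
\]
So for a.e.\ $t$ there is a subsequence along which
$\per(\{u^j_i>t\})\to\per(D_i)$ for all $i$. By Sard's theorem we can take $t$ to
be a regular value of every $u^j_i$. Put $D^j_i=\{u^j_i>t\}$.
\end{proof}

\subsection{Filling in a step}
We use the cone deformation of Smith \cite{Sm}, as adapted in \cite{CD,DT}. A
logarithmic choice of radius makes local area bounds unnecessary.

\begin{lemma}\label{l:cone}
There is a constant $C=C(M)$ such that the following holds for all small $r$.
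Let $E,F$ be open sets with smooth boundary and perimeter less than $a$, which
agree outside $B_r(x)$. Then they are joined by a path of open sets $\Omega_t$
such that $\partial\Omega_t\cup\{x\}$ is a generalized smooth family with
$P_t=\{x\}$, and
\[
\cH^n(\partial\Omega_t)\leq(1+C/|\log r|)\,a .
\]
\end{lemma}

\begin{proof}
We work in normal coordinates on $B_{\sqrt r}=B_{\sqrt r}(x)$. There Euclidean
and Riemannian areas differ by a factor of at most $1+Cr$. Put
$\ell(s)=\cH^{n-1}(\partial E\cap\partial B_s)$. We have
$\int_r^{\sqrt r}\ell(s)\,ds\leq a$ and
$\int_r^{\sqrt r}ds/s=\frac12|\log r|$. So there is $s\in(r,\sqrt r)$ such that
$\partial B_s$ is transversal to $\partial E$ and
\begin{equation}\label{e:log}
s\,\ell(s)\leq3a/|\log r| .
\end{equation}
Let $K$ be the open cone with vertex $x$ over $E\cap\partial B_s$.

\medskip

{\bf Step 1: Making the sets conical near $\partial B_s$.}
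Take a smooth function $h$ with $0\leq h'\leq2$, $h(\rho)=\rho$ for
$|\rho-s|\geq\eps$, and $h\equiv s$ near $s$. For $\tau\in[0,1]$ take the
preimage of $E$ under the map given in polar coordinates by
\[
(\rho,\theta)\mapsto\big((1-\tau)\rho+\tau h(\rho),\theta\big).
\]
For small $\eps$ these maps are transversal to $\partial E$, so the preimages
form a smooth family of smooth sets. It ends at a set $\hat E$ equal to $K$ near
$\partial B_s$. Only the shell $|\rho-s|<\eps$ is affected. There the boundaries
are swept out by slices of $\partial E$ moving with speed bounded independently
of $\eps$, so their area is $O(\eps)$. For small $\eps$ all perimeters thus stay
below $a$. The same change in the shell turns $F$ into a set $\hat F$.

\medskip

{\bf Step 2: Shrinking.}
For $\lambda\in[0,1]$ let $E_\lambda$ equal $\lambda\hat E$ in $B_{\lambda s}$,
$K$ in $B_s\setminus B_{\lambda s}$, and $\hat E$ outside $B_s$. Define
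$F_\lambda$ likewise. Then $E_1=\hat E$, $F_1=\hat F$ and $E_0=F_0$. The
boundaries are smooth, except possibly at $x$ when $\lambda=0$. Shrinking does
not increase Euclidean area, and $\partial K\cap B_s$ has area at most
$Cs\ell(s)$. Hence
\[
\cH^n(\partial E_\lambda)\leq(1+Cr)a+Cs\ell(s),
\]
and the same bound holds for $F_\lambda$. By \eqref{e:log} this is the required
estimate.

Concatenate the four deformations. The sets $\partial E_\lambda\cup\{x\}$ and
$\partial E_0\cup\{x\}$ differ only in $\overline B_{\lambda s}$, which gives the
required convergence at $\lambda=0$. Changing variables in the area integrals
shows that the area is smooth in $\lambda\in[0,1]$. We make it smooth across the
junctions by reparametrizing each piece so that all derivatives vanish at its
ends.
\end{proof}

\subsection{Proof of Proposition \ref{p:smooth}}
First, any two sweepouts $\{\Gamma^0_t\}$ and $\{\Gamma^1_t\}$ are homotopic in
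the sense of Definition \ref{d:sweep}. Indeed, $\Gamma^0_0$ and $\Gamma^1_0$ are
finite sets, nonempty by Hausdorff continuity. Deform $\{\Gamma^0_t\}$ through
$\{\Gamma^0_{\beta t}\}$, with $\beta$ going from $1$ to $0$, to the constant
family $\Gamma^0_0$. Move $\Gamma^0_0$ to $\Gamma^1_0$ through finite sets, using
that $M$ is connected. Then reverse the first deformation for $\{\Gamma^1_t\}$.
Reparametrizing as above keeps the area smooth. So $\Lambda$ contains all
sweepouts.

The sets $\Omega_t$ of any sweepout form a path with
$\per(\Omega_t)\leq\cH^n(\Gamma_t)$. Hence $m_0(\Lambda)\geq W$.

Now apply Lemma \ref{l:mollify} to the $r_k$--chain containing $E_k$. By
\eqref{e:resh} and a diagonal argument we get $2r_k$--chains of smooth sets, of
height at most $W+o(1)$, with terms $\tilde E_k$ such that
$|\partial\tilde E_k|\to V$. Fill in every step by Lemma \ref{l:cone}, and add
the finitely many centers of the balls to all slices. The result is a sweepout
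$\{\Gamma^k_t\}\in\Lambda$ with $\max_t\cH^n(\Gamma^k_t)\leq W+o(1)$, one of
whose slices induces $|\partial\tilde E_k|$. Thus $m_0(\Lambda)=W$, and these
slices form a min--max sequence converging to $V$. \qed

\appendix

\section{Homotopies with fixed ends}

The definition of homotopy in \cite{DT} does not ask the intermediate families
to be sweepouts. We show here that there is still only one homotopy class if the
ends are held at $\emptyset$ and $M$, so that Theorem \ref{t:main} holds for
this variant too. For this purpose we work with families of open sets
$\Omega_t$, each lying on one side of the smooth part of its boundary, with
$\{(t,x):x\in P_t\}$ closed. We ask only that the area be continuous. We
disregard isolated points of the slices, and with them Hausdorff continuity.

It suffices to show that every loop of such sets is contractible. Fix
$r<r_0/3$. A {\em move} in a ball is a one--parameter family which is constant
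outside a compact subset of that ball.

\medskip

{\bf Step 1: A closed move in a ball of radius at most $r_0$ is contractible.}
Choose a concentric sphere in the ball which encloses the compact subset, misses
the singular points and is transversal to the boundary. Apply the two
deformations of Lemma \ref{l:cone} to all slices at once. At $\lambda=0$ the
loop is constant. The same deformations show that two sets which agree outside a
compact subset of the ball are joined by a move in it. That move is therefore
unique up to homotopy.

\medskip

{\bf Step 2: Every family is homotopic, with fixed ends, to a concatenation of
moves in balls of radius $r$.}
By compactness it suffices to treat a short interval near a given $t_0$. Surround
the points of $P_{t_0}$ by disjoint balls of radius less than $r/2$. Away from
these points $\partial\Omega_t$ is a small graph over $\partial\Omega_{t_0}$.
Hence $\Omega_t=(\exp X_t)(\Omega'_t)$, where the vector fields $X_t$ are small
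in $C^1$ and $\Omega'_t$ changes only in compact subsets of the balls. Let
$\{\chi_j\}$ be a finite partition of unity subordinate to balls of radius
$r/2$. Give the change of $\Omega'_t$ in each ball its own parameter, and replace
$X_t$ by $\sum_j\chi_jX_{t_j}$. We obtain a family over a cube. Its diagonal is
the given family, and each edge is a move in a ball of radius $r$.

\medskip

{\bf Step 3: A loop of moves is contractible.}
Let $\Omega_0,\dots,\Omega_N=\Omega_0$ be its vertices, and let $B^i$ be the ball
of the move from $\Omega_i$ to $\Omega_{i+1}$. Given $x$, choose $s\in(r/2,r)$ so
that $\partial B_s(x)$ misses the singular points of all the $\partial\Omega_i$
and is transversal to these boundaries. Round the corner of
$\Omega_i\setminus\overline B_s(x)$ by setting
\[
\Omega^*_i=\big\{{\max}_\eps\big(d_i,\,s-\dist(\cdot,x)\big)<0\big\}.
\]
Here $d_i$ is the signed distance to $\partial\Omega_i$, negative inside, and
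$\max_\eps\geq\max$ is a regularized maximum with $\eps$ small. This rule is
local. So Step 1 joins $\Omega_i$ to $\Omega^*_i$ by a move in $B_r(x)$, and
$\Omega^*_i$ to $\Omega^*_{i+1}$ by a move in $B^i$.

Each square $\Omega_i,\Omega_{i+1},\Omega^*_{i+1},\Omega^*_i$ is contractible.
If $B^i$ and $B_r(x)$ are disjoint, run the two moves with independent
parameters. Otherwise the square is a closed move in $B_{3r}(x)$. The loop is
thus homotopic to a loop of moves with vertices
$\Omega^*_i\subset\Omega_i\setminus B_{r/2}(x)$. Repeat this for finitely many
balls $B_{r/2}(x)$ covering $M$. All vertices are then empty, so every move is
closed and Step 1 applies. \qed

\end{document}
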